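\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\W}{\mathcal W}
\newcommand{\PP}{\mathcal P}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title[Zhu's algebra of $\W(p)_Q$]{On Zhu's algebra of the higher rank
triplet vertex algebra $\W(p)_Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adamovi\'c and Milas described Zhu's algebra of the triplet vertex algebra
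$\W(p)$. We determine Zhu's algebra of its $\mathfrak{sl}_3$ analogue
$\W(p)_{A_2}$ for every $p\ge2$. It is a sum of $3p^2$ explicit ideals, and
both it and the $C_2$-algebra have dimension $36p^2-18p+1$. For every
simply-laced root lattice $Q$ with Coxeter number $h\le p+1$, we show that
highest weight vectors of the principal $\W$-algebra in $\W(p)_Q$-modules are
described exactly by cohomology rings of regular nilpotent Hessenberg
varieties, and that cohomology rings of flag varieties split off from Zhu's
algebra. Finally, Zhu's algebra splits into one ideal per irreducible module
if and only if $Q$ has rank at most two.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

A $C_2$-cofinite vertex operator algebra $V$ comes with two
finite-dimensional algebras: Zhu's algebra $A(V)$ and the Poisson algebra
$\PP(V)=V/C_2(V)$ \cite{Zhu}. When $V$ is rational, $A(V)$ can be read off from
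the list of irreducible modules. Otherwise this list gives only the semisimple
quotient, and the radical has to be found by other means. One always has
$\dim A(V)\le\dim\PP(V)$, and Gaberdiel and Gannon asked when equality holds
\cite{GG}. It holds for the integrable affine vertex algebras of type $A$
\cite{FFL} and fails for the $E_8$ lattice. The recent general comparison of
the two algebras in \cite{DGRZ} is modulo nilpotent elements, so it does not
decide this question.

The basic irrational example is the triplet algebra $\W(p)$. Adamovi\'c and
Milas \cite{AM1} proved that it is $C_2$-cofinite and has $2p$ irreducible
modules. They split $A(\W(p))$ into $2p$ ideals and showed, for prime $p$, that
\begin{equation}\label{rankone}
A(\W(p))\cong \C\oplus\big(\C[x]/(x^2)\big)^{\oplus(p-1)}\oplus M_2(\C)^{\oplus p}.
\end{equation}
This is now known for all $p$, together with $\dim\PP(\W(p))=6p-1$ (see
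\cite{AM2}, and also \cite{NT}). For another irrational example in which both
algebras have been computed, see \cite{AV}.

Feigin and Tipunin \cite{FT} attached a vertex algebra $\W(p)_Q$ to every
simply-laced root lattice $Q$, with $\W(p)_{A_1}=\W(p)$. The case $Q=A_2$ is
the setting of Semikhatov's octuplet algebra \cite{Se}; for $p=2$ see also
\cite{AMW}. For $p\ge h-1$, where $h$ is the Coxeter number, Sugimoto
\cite{S1,S2} proved that $\W(p)_Q$ is simple and decomposed it over the
principal $\W$-algebra. The equality
$\dim A(\W(p)_Q)=\dim\PP(\W(p)_Q)$ is part (5) of
\cite[Conjecture 3.2]{AM3}. As far as we know, neither side has been computed
beyond rank one. Our first two results settle rank two.

\medskip
\noindent{\bf Theorem A.} {\em For every $p\ge2$, the algebra $\W(p)_{A_2}$ is
strongly generated by vectors of conformal weights $2$ and $3$, eight vectors
of weight $3p-2$ and eight of weight $3p-1$. Moreover
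$$\dim A(\W(p)_{A_2})=\dim\PP(\W(p)_{A_2})=36p^2-18p+1 .$$}

\noindent{\bf Theorem B.} {\em For every $p\ge 2$, $A(\W(p)_{A_2})$ is a direct
sum of ideals $A_\mu$, indexed by the pairs of integers $\mu=(\mu_1,\mu_2)$
with $0\le\mu_i<2p$ and $\min\mu_i<p$. They are as follows.
\begin{itemize}
\item[(I)] If $\mu_1+\mu_2<p$, then $A_\mu$ is the cohomology ring of a point,
of $\mathbb P^2$, or of the variety of complete flags in $\C^3$, according as
two, one or none of the $\mu_i$ vanish.
\item[(II)] If $\max\mu_i<p\le\mu_1+\mu_2$, then $A_\mu$ is the
$12$-dimensional algebra
$$\C[x_1,\dots,x_{10}]/(x_ix_j,\ x_i^2-x_j^2: i\ne j).$$
\item[(III)] If $\max\mu_i\ge p$, $\min\mu_i\ge1$ and $\mu_1+\mu_2<2p$, then
$A_\mu\cong M_3(\C[x]/(x^2))$.
\item[(IV)] In all other cases $A_\mu\cong M_3(\C)$.
\end{itemize}}
\medskip

In particular $\W(p)_{A_2}$ is $C_2$-cofinite and irrational, and has $3p^2$
irreducible modules. Thus all three main theorems of \cite{AM1} extend to
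$\mathfrak{sl}_3$, with no condition on $p$.

Much of the proof works in any rank. Let $\g$ be the simple Lie algebra with
root lattice $Q$, $G$ its adjoint group and $e\in\g$ a principal nilpotent
element. A dominant integral weight $\mu$ defines a grading
$\g=\bigoplus_j\g_j$, a parabolic subgroup $P_\mu$ with Lie algebra
$\g_{\ge0}$, and a regular nilpotent Hessenberg variety
$$X_\mu=\{gP_\mu\in G/P_\mu:\ \operatorname{Ad}(g^{-1})e\in\g_{>-p}\}.$$
Let $Z$ be Zhu's algebra of the principal $\W$-algebra inside $\W(p)_Q$. We
call a vector in a module {\em singular} if it is killed by all modes of this
subalgebra that lower the conformal weight. The algebra $Z$ acts on singular
vectors. It also acts on $H^*(X_\mu)=H^*(X_\mu,\C)$, as explained in
Section~\ref{s:log}.

\medskip
\noindent{\bf Theorem C.} {\em Let $p\ge\max(2,h-1)$. If $y$ is a singular
vector in a weak $\W(p)_Q$-module, then $Zy$ is a finite direct sum of
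quotients of the modules $H^*(X_\mu)$. Conversely, every $H^*(X_\mu)$ is of the
form $Zy$.}

\medskip
\noindent{\bf Theorem D.} {\em Let $p\ge\max(2,h-1)$, and let $\theta$ be the
highest root.
\begin{itemize}
\item[(i)] For each dominant integral $\mu$ with $(\mu,\theta)<p$, the ring
$H^*(G/P_\mu)$ is a direct factor of $A(\W(p)_Q)$.
\item[(ii)] $A(\W(p)_Q)$ is a direct sum of ideals having one irreducible
module each if and only if $Q=A_1$ or $Q=A_2$.
\end{itemize}}
\medskip

For $Q=A_1$, part (i) identifies the two-dimensional ideals in
\eqref{rankone} with $H^*(\mathbb P^1)$. Part (ii) shows that $A_2$ is the last
case in which a decomposition of the shape found in \cite{AM1} exists. In rank
at least three we do not determine the whole of Zhu's algebra.

As in \cite{AM1,AM2}, we evaluate zero modes on Fock spaces. The polynomial
computed in \cite[Theorem 3.5]{AM1} is replaced by a determinant formula
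(Section~\ref{s:det}), modelled on that of Parthasarathy, Ranga Rao and
Varadarajan \cite{PRV}. Its leading term bounds $\PP(V)$ from above
(Section~\ref{s:c2}). Its local form at integral weights bounds $A(V)$ from
below (Sections~\ref{s:log} and~\ref{s:zhu}).

\section{The vertex algebra $\W(p)_Q$}

We identify the Cartan subalgebra $\h$ with $\h^*$, so that roots have square
length $2$. We write $\Phi_+$, $\alpha_i$, $\varpi_i$, $\rho$, $P$, $P_+$, $W$
for the positive roots, simple roots, fundamental weights, Weyl vector, weight
lattice, dominant integral weights and Weyl group. The irreducible $\g$-module
of highest weight $\lambda$ is $L(\lambda)$, with highest weight vector
$v_\lambda$. Throughout, $p\ge\max(2,h-1)$ and $Y(a,x)=\sum a_nx^{-n-1}$.

For $\mu\in\h$ let $\pi_\mu$ be the Fock module of highest weight
$((p-1)\rho-\mu)/\sqrt p$, with generator $|\mu\rangle$. The lattice vertex
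algebra of $L=\sqrt p\,Q$ is
$V_L=\bigoplus_{\nu\in Q}\pi_{(p-1)\rho+p\nu}$, and we call $\nu$ the
{\em charge}. The charge zero part is the Heisenberg vertex algebra $\pi$. The
conformal vector $\omega$ is the standard one plus
$\frac{p-1}{\sqrt p}\rho(-2){\bf 1}$. The space
$\bigoplus_{\nu\in Q}\pi_{\mu+p\nu}$ is a twisted $V_L$-module, untwisted for
$\mu\in P$. The vector $|\mu\rangle$ has conformal weight
$\Delta(\mu)=(|\mu|^2-(p-1)^2|\rho|^2)/2p$, and we put
$$d_\mu(\nu)=\Delta(\mu+p\nu)-\Delta(\mu)=(\mu,\nu)+\tfrac p2|\nu|^2 .$$
Let $f_i=e^{\sqrt p\alpha_i}_0$. This operator lowers the charge by $\alpha_i$
and preserves the conformal weight. By definition,
$$V=\W(p)_Q=\bigcap_i\operatorname{Ker}_{V_L}e_0^{-\alpha_i/\sqrt p}.$$

\begin{theorem}[Sugimoto \cite{S1,S2}]\label{sug}
The $f_i$ satisfy the Serre relations on $V_L$-modules. The group $G$ acts on
$V$ by automorphisms, with the $f_i$ as lowering Chevalley generators and with
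$\h$ acting by the charge. The algebra $V$ is simple, $V^G$ is the universal
principal $\W$-algebra of $\g$ at level $p-h$ (equivalently $1/p-h$), and
$$V=\bigoplus_{\lambda\in Q\cap P_+}L(\lambda)\otimes T_\lambda .$$
Here $T_\lambda$ is an irreducible $V^G$-module, isomorphic to the
Drinfeld--Sokolov reduction of the Weyl module of highest weight $\lambda$ and
level $1/p-h$. The top of $v_\lambda\otimes T_\lambda$ is
$\C e^{-\sqrt p\lambda}$.
\end{theorem}

Put $C_\lambda=\frac p2(\lambda,\lambda+2\rho)$. The top of $T_\lambda$ has
conformal weight $\Delta_\lambda=C_\lambda-(\lambda,\rho)$. Thus $V_0=\C{\bf1}$
and $V_1=0$, so $V$ has a nondegenerate invariant bilinear form \cite{Li1}. We
denote by $\pr:V\to V^G$ the $G$-invariant projection.

Let $m_1,\dots,m_m$ be the generalized exponents of $L(\lambda)$, where
$m=\dim L(\lambda)_0$ \cite{Ko}. They satisfy
\begin{equation}\label{exps}
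\sum_jm_j=\sum_{\alpha\in\Phi_+}\sum_{i\ge1}\dim L(\lambda)_{i\alpha},
\end{equation}
as one sees by differentiating Hesselink's formula \cite{He} for
$\sum_jq^{m_j}$ at $q=1$.

\begin{lemma}\label{fibre}
Let $\overline T_\lambda$ be the quotient of $T_\lambda$ by the span of the
vectors $w_{-1}t$, with $w\in V^G$ of positive weight. Then
$\overline T_\lambda\cong L(\lambda)$, with $L(\lambda)_\nu$ in conformal
weight $C_\lambda-(\nu,\rho)$, and $L(-1)$ acts as a principal nilpotent
element. The quotient of $\overline T_\lambda$ by the images of all $w_0$,
$w\in V^G$, has a basis represented by vectors $t_1,\dots,t_m$ of conformal
weights $C_\lambda-m_j$.
\end{lemma}

\begin{proof}
By \cite[Theorem 7.1]{Ar}, the $C_2$-quotient of the Drinfeld--Sokolov
reduction of a Weyl module is the Hamiltonian reduction of its $C_2$-quotient,
as a Poisson module on the Slodowy slice through the principal nilpotent
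element $f$. The $C_2$-quotient of the Weyl module is
$\C[\g]\otimes L(\lambda)$, and the bracket with an invariant polynomial $F$
acts on the fibre at $x$ by $dF(x)\in\g$. The space $\overline T_\lambda$ is
the fibre at $f$ of the reduction, which gives the first claim. By \cite{Ko},
the elements $dF(f)$ span the centralizer $\g^f$, and $\rho$ acts on
$L(\lambda)/\g^fL(\lambda)$ with eigenvalues $m_j$.
\end{proof}

Write $V|\gamma\rangle$ for the span of the coefficients of
$Y(a,x)|\gamma\rangle$, $a\in V$, and $V|\gamma\rangle_\nu$ for its component in
$\pi_{\gamma+p\nu}$.

\begin{lemma}\label{lower}
Let $J$ be a set of nodes with $(\gamma,\alpha_i)\in\Z_{\ge0}$ for $i\in J$,
and put $k_i=\lfloor(\gamma,\alpha_i)/p\rfloor$.
\begin{itemize}
\item[(i)] If $\gamma\in P$, then $V|\gamma\rangle$ is generated under the
$f_i$, $i\in J$, by the components $V|\gamma\rangle_\nu$ with
$(\nu,\alpha_i)\ge-k_i$ for all $i\in J$.
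\item[(ii)] If $i\in J$ and $n=-(\nu,\alpha_i)-k_i>0$, then
$V|\gamma\rangle_\nu=f_i^nV|\gamma\rangle_{\nu+n\alpha_i}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $f_i^{k_i+1}|\gamma\rangle=0$, because
$d_\gamma(-(k_i+1)\alpha_i)>0$. Let $U$ be the irreducible module of highest
weight $(k_i)_{i\in J}$ for the semisimple subalgebra attached to $J$. As a
module over the $f_i$, the space generated by $|\gamma\rangle$ is a quotient of
$U$. Hence $V|\gamma\rangle$ is a quotient of a sum of copies of $V\otimes U$.
A finite-dimensional module is generated under the $f_i$ by its vectors of
dominant weight, and (i) follows. For (ii) take $J=\{i\}$. In a
finite-dimensional $\mathfrak{sl}_2$-module, $f_i^n$ maps weight $n$ onto
weight $-n$.
\end{proof}

\section{A determinant formula}\label{s:det}

For $v\in V_L$ let $\ph^\nu_\mu(v)$ be the coefficient of $|\mu+p\nu\rangle$ in
$Y(v,1)|\mu\rangle$. As a function of $\mu$ it is a polynomial
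$\ph^\nu(v)\in S=\C[\h]$, which depends only on the charge $\nu$ part of $v$.
We write $\ph=\ph^0$. For homogeneous $v$ we have $\deg\ph(v)\le\wt v$, and we
let $\sigma(v)$ be the part of $\ph(v)$ of degree $\wt v$. The maps $\ph$ and
$\sigma$ induce isomorphisms $A(\pi)\cong S$ and $\PP(\pi)\cong S$. They also
identify $A(V^G)$ and $\PP(V^G)$ with $Z=S^W$ (see \cite{ACL}).

A zero weight vector of a $G$-module has {\em type $n$} for the root $\alpha$
if it lies in a sum of $(2n+1)$-dimensional irreducible modules for the
$\mathfrak{sl}_2$ of $\alpha$. Put
$$q_n(t)=\prod_{j=1}^n\ \prod_{i\in\Z,\ |i|<jp}(t-i),\qquad \deg q_n=pn(n+1)-n .$$
We regard a root $\alpha$ also as a linear function on $\h$.

\begin{lemma}\label{div}
Let $v\in V$ have charge zero. Then $\ph_{w\mu}(wv)=\ph_\mu(v)$ for $w\in W$.
If $v$ has type $n$ for $\alpha$, then $q_n(\alpha)$ divides $\ph(v)$.
\end{lemma}

\begin{proof}
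Let $v$ have type $n$ for $\alpha=\alpha_i$. The vectors of $V$ with charge in
$\Z\alpha$ lie in $\W(p)\otimes\pi^\perp$, where $\pi^\perp$ is the Heisenberg
algebra of $\alpha^\perp$, and $f_i$ acts on the first factor. We have
$v=f_i^nv'$ with $f_i^{2n+1}v'=0$. By \cite[Theorem 1.1, Proposition 1.3]{AM1},
$v\in M_n\otimes\pi^\perp$, where $M_n$ is the Virasoro module generated by the
primary vector $f_i^ne^{-n\sqrt p\alpha}$. By Lemma~\ref{morris}, $\ph$ sends
this vector to a nonzero multiple of $q_n(\alpha)$. So
$\ph(M_n)=q_n(\alpha)\C[\alpha^2]$. Since $\ph(a\otimes b)=\ph(a)\ph(b)$, the
polynomial $\ph(v)$ is divisible by $q_n(\alpha)$ and has parity $(-1)^n$ under
$s_\alpha$. Also $s_\alpha v=(-1)^nv$. This proves equivariance for simple
reflections, hence for $W$. Divisibility for the other roots follows.
\end{proof}

Let $R_\lambda$ be the $S$-module of linear maps $L(\lambda)_0\to S$ that send
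vectors of type $n$ for $\alpha$ into $q_n(\alpha)S$, for all $\alpha$ and $n$.
Define $R_\lambda^{\rm gr}$ in the same way, with $\alpha^{\deg q_n}$ in place
of $q_n(\alpha)$. For $t\in T_\lambda$ we write $\ph(t)\in R_\lambda^W$ for the
map $v\mapsto\ph(v\otimes t)$, and similarly $\sigma(t)$ and $\ph^\nu(t)$.

Let $A(T_\lambda)$ be the Frenkel--Zhu bimodule over $Z$ \cite{FZ}. The map
$\ph^\nu_\mu$ factors through it. It turns the right action of $Z$ into
evaluation at $\mu$, and the left action into evaluation at $\mu+p\nu$.

\begin{theorem}\label{det}
\begin{itemize}
\item[(i)] The maps $\ph^\nu$ embed $A(T_\lambda)$ in
$\bigoplus_\nu\Hom(L(\lambda)_\nu,S)$.
\item[(ii)] Let $m_{\alpha,n}$ be the dimension of the space of vectors of type
$n$ for $\alpha$ in $L(\lambda)_0$. Up to a nonzero constant,
$$\det\big(\ph(t_1),\dots,\ph(t_m)\big)=\prod_{\alpha\in\Phi_+}\prod_nq_n(\alpha)^{m_{\alpha,n}}.$$
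\item[(iii)] The $\ph(t_j)$ form an $S$-basis of $R_\lambda$ and a $Z$-basis of
$R_\lambda^W$. The same holds for the $\sigma(t_j)$ and $R^{\rm gr}_\lambda$.
Moreover $\ph$ identifies $A(T_\lambda)/[Z,A(T_\lambda)]$ with $R_\lambda^W$.
\end{itemize}
\end{theorem}

\begin{proof}
In $A(T_\lambda)$ the leading terms of $t*w$ and of $w*t-t*w$ are $w_{-1}t$ and
$w_0t$. So by Lemma~\ref{fibre}, $A(T_\lambda)$ is generated as a right
$Z$-module by $\dim L(\lambda)$ elements, and
$A(T_\lambda)/[Z,A(T_\lambda)]$ is generated by the $t_j$.

Take $\eta\in Q\cap P_+$ far from the walls and $\mu=(p-1)\rho+p\eta$. Then
$|\mu\rangle$ spans the top of $v_\eta\otimes T_\eta\subset V$. Let
$0\ne v\in L(\lambda)_\nu$. We claim that
$\ph_\mu^\nu(v\otimes T_\lambda)\neq0$. Let $\sum v'_k\otimes v''_k$ be the
projection of $v\otimes v_\eta$ to the $L(\eta+\nu)$-isotypic part of
$L(\lambda)\otimes L(\eta)$. It is a nonzero highest weight vector, because
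$\eta$ is far from the walls \cite{PRV}. The formula
$\sum_kY(v'_k\otimes t,x)(v''_k\otimes t')$ defines a $V^G$-intertwining
operator from $T_\lambda\times T_\eta$ to $T_{\eta+\nu}$. It is nonzero, since
$Y:V\otimes V\to V((x))$ is injective for simple $V$ \cite[Lemma 3.1]{DM}. As
the modules are irreducible, its matrix coefficient between the two top levels
is nonzero for some $t$. Up to a nonzero constant this coefficient is
$\ph^\nu_\mu(v\otimes t)$, because $|\mu+p\nu\rangle$ spans the subspace of $V$
of its charge and conformal weight, and lies in the $L(\eta+\nu)$-isotypic
part. The claim follows.

Different $\nu$ give different characters of the left action. So the
functionals $\ph^\nu_\mu(v\otimes\cdot)$, for $v$ in a weight basis of
$L(\lambda)$, are linearly independent. Their matrix on the $\dim L(\lambda)$
generators is therefore invertible at this $\mu$, which proves (i). In the same
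way the determinant in (ii) is nonzero.

The determinant of any $m$ elements of $R_\lambda$ is divisible by the product
in (ii). Taking the trace of the Casimir operator on $L(\lambda)_0$, and using
\eqref{exps}, we get
$$mC_\lambda=p\sum_{\alpha,n}n(n+1)m_{\alpha,n},\qquad \sum_jm_j=\sum_{\alpha,n}n\,m_{\alpha,n}.$$
So the product has degree $\sum_j\wt t_j$, and this number bounds the degree of
the determinant. This proves (ii), and also the corresponding formula for the
top degree parts $\sigma(t_j)$. Cramer's rule now shows that these are bases of
$R_\lambda$ and $R_\lambda^{\rm gr}$. Averaging over $W$ gives the statement on
invariants. The last assertion holds because the generators $t_j$ go to a
basis.
\end{proof}

\section{The $C_2$-algebra of $\W(p)_{A_2}$}\label{s:c2}

In this section $Q=A_2$ and $p\ge2$. We have $\Delta_\theta=3p-2$,
$\Delta_{3\varpi_i}=6p-3$, and $\Delta_\lambda\ge 8p-4$ for all other
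$\lambda\ne0$. By Lemma~\ref{fibre},
$\overline T_\theta/L(-1)\overline T_\theta$ is spanned by two vectors $u,u'$ of
weights $3p-2$ and $3p-1$. They serve as $t_1,t_2$.

Put $\beta=\alpha_1$, so that $\beta^\perp=\C\varpi_2$. Below, $y:\h\to\h$ is a
$W$-equivariant polynomial map, $s\in S$ is $W$-anti-invariant, and
$\tau\in Z$. Define graded $Z$-modules
\begin{align*}
E_0&=\{y:\ \beta^{2p-1}\mid(y,\beta)\},\\
E_1&=\{(y,s):\ y\in E_0,\ \beta^{4p-1}\mid(y,\beta)+s\},\\
E_2&=\{(y,\tau):\ y\in E_0,\ \beta^{6p-2}\mid(y,\varpi_2)-\tau\}.
\end{align*}
By Theorem~\ref{det}, $\sigma(u),\sigma(u')$ is a basis of $E_0$. In the usual
coordinates with $x_1+x_2+x_3=0$, the formula
$$(y,x_i-x_j)=\int_{x_j}^{x_i}\zeta^k\prod_{l=1}^3(\zeta-x_l)^{p-1}d\zeta\qquad(k=0,1),$$
familiar from the theory of quasi-invariants \cite{BM}, defines elements of
$E_0$ of degrees $3p-2$ and $3p-1$. Since $Z_1=0$, they are nonzero multiples of
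$\sigma(u)$ and $\sigma(u')$. In particular
\begin{equation}\label{exact}
\beta^{2p}\nmid\sigma(\beta\otimes a)\qquad(a=u,u').
\end{equation}

Next, $\sigma(T_{2\theta})\cong E_2$. To see this, view $L(2\theta)$ as the space
of quadratic functions on traceless matrices $(x_{ij})$ of rank one. The
diagonal of such a matrix is an arbitrary element of $\h$. So the projection
$\Sym^2\g\to L(2\theta)$ maps $\Sym^2\h\cong\h\oplus\C$ isomorphically onto the
three-dimensional space $L(2\theta)_0$. The type $1$ vector for $\beta$ is
$(x_{11}-x_{22})x_{33}$. The type $2$ vector is
$(x_{11}-x_{22})^2-\frac13x_{33}^2$, and both of its components in $\h\oplus\C$
are nonzero. After rescaling the two summands, Theorem~\ref{det} gives the
claim. The generalized exponents of $L(2\theta)$ are $2,3,4$, so $E_2$ has a
basis in degrees $8p-4$, $8p-3$, $8p-2$.

For $a,b\in\{u,u'\}$ and $k\ge1$ consider the $G$-map
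$$\Psi=\Psi^{a,b}_k:\g\otimes\g\to C_2(V),\qquad x\otimes x'\mapsto(x\otimes a)_{-k-1}(x'\otimes b).$$
It sends $\h\otimes\h$ into $C_2(\pi)$, so
\begin{equation}\label{hh}
\sigma\Psi(\h\otimes\h)=0 .
\end{equation}

\begin{lemma}\label{alt}
If $(y,s)\in E_1$, then $y=\sigma(t)$ for some $t\in T_\theta$ with
$\g\otimes t\subset C_2(V)$. Moreover
$L(3\varpi_i)\otimes T_{3\varpi_i}\subset C_2(V)$ for $i=1,2$.
\end{lemma}

\begin{proof}
Let $\beta_1,\beta_2,\beta_3$ be $\alpha_1,\alpha_2,-\theta$. Choose root
vectors with $(x_\alpha,x_{-\alpha})=1$, and put
$$F_i=\sigma\Psi(x_{\beta_i}\otimes x_{-\beta_i}-x_{-\beta_i}\otimes x_{\beta_i}),\qquad
y=\sum_iF_i\beta_i,\qquad s=\sum_iF_i .$$
The restriction of $\Psi$ to $\g\subset\Lambda^2\g$, suitably normalized, is
$x\mapsto x\otimes t$ with $\sigma(t)=y$. Also $(y,\beta)+s=3F_1$.

We compute the lowest power of $\beta$ in $F_1$. Inside
$\W(p)\otimes\pi^\perp$, the vectors $x_{\pm\beta}\otimes a$ and
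$\beta\otimes a$ are the three generators of $\W(p)$ of weight $2p-1$, tensored
with a common $\eta_a\in\pi^\perp$, plus terms whose first factor has larger
weight. By \eqref{exact}, $\sigma(\eta_a)\ne0$. For $\eta,\eta'\in\pi^\perp$,
the series $\sigma(Y(\eta,z)\eta')$ is $\sigma(\eta)\sigma(\eta')$ plus negative
powers of $z$. On $\W(p)$, the map $\sigma$ sends vectors of weight $d$ into
$\C\beta^d$. Hence
$$\sigma\Psi(x_\beta\otimes x_{-\beta})\equiv g_k\,\sigma(\eta_a)\sigma(\eta_b)\,\beta^{4p-2+k}\pmod{\beta^{4p-1+k}},$$
where $g_k$ is, up to normalization, the constant in Lemma~\ref{bpz}. It is
nonzero for odd $k$. Now $F_1$ is twice the $s_\beta$-odd part of the left side.
So for odd $k$ it vanishes to order exactly $4p-2+k$ along $\beta=0$. In
particular $(y,s)\in E_1$.

The maps $\Psi_1^{u,u}$, $\Psi_1^{u,u'}$, $\Psi_3^{u,u}$ thus give nonzero
elements $r_1,r_2,r_3\in E_1$ of degrees $6p-3$, $6p-2$, $6p-1$. Comparing orders
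of vanishing, we see that $r_3\notin Z_2r_1$. We apply Lemma~\ref{gap}. A basis
of $E_1$ has average degree $6p-2$. The submodule $y=0$ has its generator in
degree $12p-3$, and the submodule $s=0$ has a basis in degrees $6p-2$, $6p-1$.
So the degrees of $E_1$ have no gaps. As $r_1\ne0$, they are $6p-3$, $6p-2$,
$6p-1$. Therefore $r_1,r_2,r_3$ is a basis, which proves the first claim.

For degree reasons $r_1$ has $s\ne0$. In
$\Lambda^2\g=\g\oplus L(3\varpi_1)\oplus L(3\varpi_2)$, the plane
$L(3\varpi_1)_0\oplus L(3\varpi_2)_0$ is spanned by $\Lambda^2\h$ and
$\sum x_{\beta_i}\wedge x_{-\beta_i}$. By \eqref{hh}, the kernel of
$\sigma\Psi_1^{u,u}$ on this plane is $\Lambda^2\h$. The diagram automorphism
preserves $\Lambda^2\h$ and exchanges the two summands, so $\Psi_1^{u,u}$ is
nonzero on both. Hence the top levels of $L(3\varpi_i)\otimes T_{3\varpi_i}$ lie
in $C_2(V)$. By Lemma~\ref{fibre} they generate these modules under the
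operators $w_{-1}$ and $w_0$, which preserve $C_2(V)$.
\end{proof}

\begin{lemma}\label{sym}
If $(y,\tau)\in E_2$, then $\tau\in\sigma(V^G\cap C_2(V))$, and $y=\sigma(t)$
for some $t\in T_\theta$ with $\g\otimes t\subset C_2(V)$.
\end{lemma}

\begin{proof}
Identify $T_\lambda$ with $v_\lambda\otimes T_\lambda$. Being irreducible,
$T_{2\theta}$ is spanned by the vectors $a_nb$ with $a,b\in T_\theta$. Work in
$\overline T_{2\theta}/L(-1)\overline T_{2\theta}$. If $a$ or $b$ has the form
$w_{-1}t$ or $L(-1)t$, then the associativity and commutator formulas express
$a_nb$ through products with smaller $\wt a+\wt b$. So we may take
$a,b\in\{u,u'\}$. Then $\wt a+\wt b\le6p-2<\Delta_{2\theta}$, and only $n\le-2$
contributes. Therefore $E_2$ is generated by the images under $\sigma$ of the
$L(2\theta)$-components of the maps $\Psi$.

On $\Sym^2\g=\C\oplus\g\oplus L(2\theta)$, a map $\Psi$ is given by three vectors
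$w\in V^G$, $t\in T_\theta$, $t'\in T_{2\theta}$. Write $\sigma(t')=(y,\tau)$.
Apply \eqref{hh} to the two summands of $\Sym^2\h$. This gives
$y\in\C\sigma(t)$ and $\tau\in\C\sigma(w)$.
\end{proof}

We can repeat this proof with
$\Res_x(1+x)^{\wt a}x^{-k-1}Y(\,\cdot\otimes a,x)(\,\cdot\otimes b)$ in place of
$\Psi$, and with $\ph$ in place of $\sigma$. This map has leading term $\Psi$,
takes values in $O(V)$, and sends $\h\otimes\h$ into $O(\pi)$. If
$v_0\in L(2\theta)_0$ is the $W$-invariant vector, we obtain
\begin{equation}\label{trig}
\ph(v_0\otimes T_{2\theta})\subset\ph(V^G\cap O(V)).
\end{equation}

\begin{proposition}\label{gen}
The algebra $V$ is strongly generated by $\g\otimes u$, $\g\otimes u'$ and the
two generators of $V^G$. The image of $Z$ in $A(V)$ is central.
\end{proposition}

\begin{proof}
Let $U$ be the span of the monomials in negative modes of these vectors,
applied to ${\bf1}$. By Lemmas~\ref{fibre} and~\ref{alt}, every vector of
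positive weight at most $6p-3$ is a combination of generators, of vectors
$L(-1)a$, and of vectors $a_{-1}b$ with $a,b$ of positive weight. The usual
induction on the weight \cite{Li2} shows that $U$ contains all vectors of
weight at most $6p-3$.

In particular $a_nb\in U$ for any two generators $a,b$ and any $n\ge0$. The
generators in each of its monomials have total weight less than
$\wt a+\wt b$. By induction on the total weight we can therefore reorder any
monomial in the modes of the generators, and $U$ is a subalgebra. It is
$G$-stable, and contains $V^G$ and the vectors $e^{-\sqrt p\lambda}$ for
$\lambda=\theta,3\varpi_1,3\varpi_2$. These weights generate the monoid
$Q\cap P_+$, so $U=V$ by Theorem~\ref{sug}.

The module $A(T_\theta)/[\omega,A(T_\theta)]$ is generated by $u,u'$. It
therefore equals its quotient $A(T_\theta)/[Z,A(T_\theta)]$, which is free of
rank two. As $[\omega]$ is central in $A(V)$, the image of $Z$ commutes with all
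generators.
\end{proof}

\begin{theorem}\label{upper}
$\dim\PP(V)\le36p^2-18p+1$.
\end{theorem}

\begin{proof}
A product in $\PP(V)$ of two vectors from $\g\otimes u$ or $\g\otimes u'$ has
weight at most $6p-2<8p-4$. By Lemma~\ref{alt} and Proposition~\ref{gen},
$\PP(V)$ is thus generated as a $Z$-module by ${\bf1}$, $\g\otimes u$ and
$\g\otimes u'$. The quotient of $T_\theta$ by $L(-1)T_\theta$ and all
$w_{-2}T_\theta$ is generated over $Z$ by $u,u'$, so $\sigma$ identifies it with
$E_0$. By Lemmas~\ref{alt} and~\ref{sym}, $\PP(V)$ is a quotient of
$N_0\oplus(\g\otimes N_1)$, where
$$N_0=\operatorname{coker}(E_2\xrightarrow{\ \tau\ }Z),\qquad
N_1=\operatorname{coker}(E_1\oplus E_2\xrightarrow{\ y\ }E_0).$$
Recall that $Z$ is a polynomial ring on generators of degrees $2$ and $3$.
Suppose a graded $Z$-module has a finite free resolution whose degrees $d$,
counted with alternating signs, satisfy $\sum\pm1=\sum\pm d=0$. Its Hilbert
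series then shows that its dimension is $\frac1{12}\sum\pm d^2$.

By Lemma~\ref{gap}, the kernel of $E_2\to Z$ has two generators, with degree sum
$24p-9$ and no gap. Their degrees are $12p-5$ and $12p-4$. So
$$12\dim N_0=(12p-5)^2+(12p-4)^2-\sum_{j=2}^4(8p-j)^2=12(8p^2-6p+1).$$

The kernel of $E_1\oplus E_2\to E_0$ is isomorphic to the module of triples
$(y,s,\tau)$ with $(y,s)\in E_1$ and $(y,\tau)\in E_2$. It has rank $4$ and
average degree $9p-3$. If only some of the components are allowed to be nonzero,
Lemma~\ref{gap} gives the following average degrees.
$$\begin{array}{c|cccccc}
\text{components}&\tau&s&y&s,\tau&y,\tau&y,s\\ \hline
\text{average}&18p-6&12p-3&15p-\frac92&15p-\frac92&10p-3&12p-4
\end{array}$$
All exceed $9p-3$, so there are no gaps. The four degrees are therefore
$9p-4$, $9p-3$, $9p-3$, $9p-2$, or all equal to $9p-3$. In either case
$$12\dim N_1\le\sum_{j=1}^2(3p-j)^2-\sum_{j=1}^3(6p-j)^2-\sum_{j=2}^4(8p-j)^2+4(9p-3)^2+2 .$$
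The right side is $42p^2-18p$. Hence $\dim N_0+8\dim N_1\le36p^2-18p+1$.
\end{proof}

\section{Logarithmic $\W(p)_Q$-modules and Hessenberg varieties}\label{s:log}

We return to general $Q$. For a linear map $\psi$ on $V$ and homogeneous
$a,b\in V$ put
$$\psi(a,b;z)=z^{\wt a}\psi(Y(a,z-1)b),$$
a formal Laurent series in $z-1$. We call $\psi$ {\em rational} if all these
series are rational functions with poles only at $0,1,\infty$. This point of
view on matrix coefficients goes back to Li's regular representation
\cite{Li3}.

If $a$ and $b$ have charges $\nu$ and $-\nu$, Wick's theorem gives
\begin{equation}\label{wick}
\ph_\mu(a,b;z)=\ph_\mu(b,a;1/z)=z^{d_\mu(\nu)}r_{a,b}(\mu;z),\qquad r_{a,b}\in S[z,(z-1)^{-1}].
\end{equation}
Up to a constant factor, the coefficient of $z^j$ in the expansion at $z=0$ is
the coefficient of $|\mu\rangle$ in $Y(b,1)y$, where $y$ is the component of
$Y(a,1)|\mu\rangle$ of conformal weight $\Delta(\mu)+j$.

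Fix $\mu\in P_+$, and write points of $\h$ as $\mu+\ep$. For $\alpha\in\Phi_+$
put $k_\alpha=\lfloor(\mu,\alpha)/p\rfloor$. The polynomial $q_n$ vanishes to
order $\max(n-k_\alpha,0)$ at $(\mu,\alpha)$. Consider regular functions
$F(\ep,g)$ on $\h\times G$ that are invariant under left translation by the
maximal torus. Let $R(\mu)$ be the space of those whose component of type $n$
for $\alpha$, with respect to left translation, is divisible by
$(\alpha,\ep)^{n-k_\alpha}$ whenever $n>k_\alpha$. It is graded by the degree in
$\ep$, and $G$ acts on it by right translation. Define a $G$-map
$$\Theta:V\to R(\mu),\qquad\Theta(v)(\ep,g)=\ph_{\mu+\ep}(gv).$$
The multiplicity space of $L(\lambda)$ in $R(\mu)$ has the same completion at
$\ep=0$ as $R_\lambda$. By Theorem~\ref{det}(iii) and the Chinese remainder
theorem, $\Theta(V)$ is dense in $R(\mu)^{W_\mu}$ for the $\ep$-adic topology.
Here $W_\mu$ is the stabilizer of $\mu$.

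Let $x_i$ be an orthonormal basis of $\g$, and put $\xi_i(\ep,g)=(\ep,gx_i)$.
Multiplication by $\xi_i$ preserves $R(\mu)$. Indeed, for each $\alpha$, the
function $\xi_i$ is the sum of a function of type $0$ and of $(\alpha,\ep)$
times a function of type $1$.

Writing $(ga)^\nu$ for the charge $\nu$ part of $ga$, set
$$\Theta^0(a,b;z)=\sum_\nu z^{d_\mu(\nu)}\,r_{(ga)^\nu,(gb)^{-\nu}}(\mu+\ep;z).$$
A {\em polar coefficient} is the coefficient of a negative power of $z$ in the
expansion of some $\Theta^0(a,b;z)$ at $z=0$. We write it as $\sum c_\nu$,
following the sum above. Only charges with $d_\mu(\nu)<0$ occur.

\begin{proposition}\label{crit}
We have $\Theta^0(a,b;z)\in R(\mu)[z^{\pm1},(z-1)^{-1}]$. Let $D$ be a
$W_\mu$-invariant functional on $R(\mu)$ that vanishes in all large degrees.
\begin{itemize}
\item[(i)] $D\Theta$ is rational if and only if $D(\xi_iR(\mu))=0$ for all $i$.
In this case $D\Theta(a,b;z)=D\Theta^0(a,b;z)$.
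\item[(ii)] If in addition $D$ kills all polar coefficients, then $D\Theta$
vanishes on $O(V)$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\xi=\sum\xi_ix_i=g^{-1}\ep$, and extend $\Theta$ and $\Theta^0$ linearly
over polynomials in the $\xi_i$. By \eqref{wick},
$\Theta^0(a,b;z)=\Theta(z^{-\xi}a,b;z)$. So the Laurent coefficients of
$\Theta^0(a,b;z)$ at $z=1$ lie in $R(\mu)$. Since
$z^N(z-1)^N\Theta^0(a,b;z)$ is a polynomial for large $N$, the first assertion
follows. Conversely,
\begin{equation}\label{logs}
\Theta(a,b;z)=\sum_{k\ge0}\frac{(\log z)^k}{k!}\,\Theta^0(\xi^ka,b;z).
\end{equation}
The $k$-th term has order at least $k$ in $\ep$, so $D$ kills all but finitely
many terms. If $D$ kills each $\xi_iR(\mu)$, only the term $k=0$ survives.

Now suppose $D\Theta$ is rational. As $\log z$ is transcendental over $\C(z)$,
we have $D\Theta^0(\xi^ka,b;z)=0$ for $k\ge1$. By \eqref{logs},
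$D\Theta(\xi a,b;z)=0$. Thus the functional
$x_i\otimes v\mapsto D(\xi_i\Theta(v))$ on $\g\otimes V$ kills the span of the
vectors $\sum_ix_i\otimes(x_ia)_nb$. This span is stable under $L(-1)$. By skew
symmetry it contains all vectors $\sum_ix_i\otimes b_n(x_ia)$. These span the
$V$-submodule generated by the vectors $\sum_ix_i\otimes x_ia$. Since $V$ is
simple, this submodule is $\g'\otimes V$ for a subspace $\g'\subset\g$. Since
$\g$ acts faithfully, $\g'=\g$. So $D(\xi_i\Theta(V))=0$. Density and the
$W_\mu$-invariance of $D$ and $\xi_i$ give (i).

In (ii), each $D\Theta(a,b;z)$ is regular at $0$. By the symmetry in
\eqref{wick} it is also regular at $\infty$. Hence
$D\Theta(a\circ b)=\Res_{z=1}(z-1)^{-2}D\Theta(a,b;z)=0$.
\end{proof}

\begin{lemma}\label{polar}
Let $\alpha\in\Phi_+$ and $n=-(\nu,\alpha)-k_\alpha$. If $n>0$ and
$d_\mu(\nu+n\alpha)\ge0$, then $(\alpha,\ep)$ divides the term $c_\nu$ of every
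polar coefficient.
\end{lemma}

\begin{proof}
Let $(\alpha,\ep)=0$, and let $a,b$ have charges $\nu,-\nu$. Conjugate $\alpha$
to a simple root, using Lemma~\ref{div}, and apply Lemma~\ref{lower}(ii). It
shows that the exponents of $z$ in the expansion of $\ph_{\mu+\ep}(a,b;z)$ at $0$
lie in $d_{\mu+\ep}(\nu+n\alpha)+\Z_{\ge0}$. Here
$d_{\mu+\ep}(\nu+n\alpha)=d_\mu(\nu+n\alpha)+(\ep,\nu)$. After division by
$z^{(\ep,\nu)}$ no negative power remains.
\end{proof}

Let $I_\mu=\{\alpha\in\Phi_+:(\mu,\alpha)<p\}$. Let $\mathcal D_\mu$ be the module
of polynomial maps $\vartheta:\h\to\h$ such that $(\alpha,\ep)$ divides
$(\alpha,\vartheta(\ep))$ for all $\alpha\in I_\mu$. We have $R(\mu)^G=\C[\ep]$,
and the adjoint isotypic part of $R(\mu)$ is spanned by the functions
$(\vartheta(\ep),gx)$ with $\vartheta\in\mathcal D_\mu$, $x\in\g$. Therefore
$$\Big(\sum_i\xi_iR(\mu)\Big)^G=\mathfrak a_\mu:=\{(\vartheta(\ep),\ep):\vartheta\in\mathcal D_\mu\}.$$
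Put $H_\mu=(\C[\ep]/\mathfrak a_\mu)^{W_\mu}$, and let $F\in Z$ act on it by
$F(\mu+\ep)$.

The set $I_\mu$ is a lower ideal of the root poset, and $\mathcal D_\mu$ is the
module of logarithmic derivations of its hyperplane arrangement. By a theorem of
Abe, Horiguchi, Masuda, Murai and Sato \cite[Theorem 1.1]{AHMMS}, the Borel map
identifies $\C[\ep]/\mathfrak a_\mu$ with the cohomology ring of
$\{gB:\operatorname{Ad}(g^{-1})e\in\g_{>-p}\}$, a variety of dimension
$|I_\mu|$. This variety is a $P_\mu/B$-bundle over $X_\mu$. Hence
$$H_\mu\cong H^*(X_\mu).$$
In particular $H_\mu$ is finite-dimensional, and $Z\to H_\mu$ is surjective.

\begin{proof}[Proof of Theorem C]
Let $y$ be singular, let $\chi$ be a functional on $Zy$, and put
$\psi(v)=\chi(o(\pr v)y)$. We claim that $\psi$ is rational. For large $N$ the
series $(z_1-z_2)^NY(a,z_1)Y(b,z_2)y$ is truncated from below in both variables,
so its homogeneous components are Laurent polynomials. By associativity,
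$o(Y(a,z-1)b)y$ is then rational in $z$, with poles only at $0,1,\infty$.
Applying $\pr$ amounts to replacing $a\otimes b$ by its $G$-invariant part. The
claim follows.

Suppose that $\mu\in\h$ is in the support of $Zy$. Then $\ph_\mu\circ\pr$ is
rational. Evaluate it on $\sum_i(x_i\otimes u)\otimes(x_i\otimes u)$, where $u$
spans the top of $T_\theta$. By \eqref{wick} we get a rational function plus
$\sum_\alpha z^{(\mu,\alpha)}r_\alpha(z)$, where $\alpha$ runs over the roots and
each $r_\alpha$ is rational. All $r_\alpha$ have the same leading term
$c(z-1)^{-2\Delta_\theta}$ at $z=1$, and $c\ne0$ because the invariant form is
nondegenerate. So the terms with $(\mu,\alpha)$ in a given class modulo $\Z$
cannot cancel. Powers of $z$ from different classes are linearly independent
over $\C(z)$. Hence $\mu\in P$.

The support of $Zy$ is thus a countable algebraic set. So it is finite, and
$\dim Zy<\infty$. If $\chi$ is supported on the summand at $\mu\in P_+$, then
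$\psi=D\Theta$ with $D$ invariant under $G$ and $W_\mu$. By
Proposition~\ref{crit}(i), $D$ kills $\mathfrak a_\mu$. So this summand is a
quotient of $H_\mu$.

Conversely, let $\psi:V\to H_\mu$ send $v$ to the class of
$\ph_{\mu+\ep}(\pr v)$. By Proposition~\ref{crit}(i) it is rational, and the poles
of $\psi(a,b;z)$ at $0$ and $\infty$ have order at most
$n=-\min_\nu d_\mu(\nu)$. Hence $\Res_{z=1}z^n(z-1)^{-2n-2}\psi(a,b;z)=0$. Also
$\psi$ kills $(L(-1)+L(0))V$. So $\psi$ factors through the higher Zhu algebra
$A_n(V)$ \cite{DLM}.

There is a $\Z_{\ge0}$-graded $V$-module $M$ whose component $M(n)$ is the
regular $A_n(V)$-module \cite{DJ}. Divide $M$ by the largest graded submodule on
whose degree $n$ part $\psi$ vanishes, and let $y$ be the image of
$1\in M(n)$. For $w\in V^G$ only the charge $\nu=0$ contributes to
$\psi(w,b;z)$, so this function is regular at $0$. This means that
$\psi(b_jw_iy)=0$ whenever $w_i$ lowers the degree and $b_j$ restores it. The
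vectors $b_jw_iy$, for all $b$ and $j$, span the submodule generated by $w_iy$.
So $w_iy=0$, and $y$ is singular. Finally $\psi$ maps $Zy$ onto $H_\mu$. By the
first part, the component of $y$ at $\mu$ generates a copy of $H_\mu$.
\end{proof}

\begin{corollary}
The largest Jordan block of $L(0)$ on singular vectors of generalized
$Z$-character $\mu\in P_+$ has size $1+\#\{\alpha\in\Phi_+:0<(\mu,\alpha)<p\}$.
\end{corollary}

\begin{proof}
Since $|\ep|^2\in\mathfrak a_\mu$, the operator $L(0)-\Delta(\mu)$ acts on
$H_\mu$ as $(\mu,\ep)/p$. This is a nonzero multiple of an ample class on
$X_\mu$, and $\dim X_\mu=\#\{\alpha\in\Phi_+:0<(\mu,\alpha)<p\}$.
\end{proof}

\section{The structure of $A(\W(p)_Q)$}\label{s:zhu}

Write $A=A(V)$. Its invariant part $A^G$ is the image of $Z$. Since $A$ is the
top level of a $V$-module, Theorem C shows that $A^G$ is finite-dimensional. For
$\mu\in P_+$ let $e_\mu\in A^G$ be the idempotent of its local factor at $\mu$
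(possibly zero), and put $A_\mu=Ae_\mu$. Then $A_\mu^G$ is a quotient of $H_\mu$.

\begin{theorem}\label{flag}
If $(\mu,\theta)<p$, then $e_\mu$ is central and $A_\mu\cong H^*(G/P_\mu)$.
\end{theorem}

\begin{proof}
The point $\mu/p$ is interior to the Voronoi cell of $Q$. So $d_{\mu'}(\nu)>0$
for all $\mu'\in W\mu$ and $\nu\neq0$. There are no nonzero polar coefficients,
and Proposition~\ref{crit} gives $A_\mu^G=H_\mu=H^*(G/P_\mu)$.

Complete $A(T_\lambda)$ at $\mu$ as a right $Z$-module, and use the embedding of
Theorem~\ref{det}(i). The operator $[\omega,\cdot\,]$ is zero on the summand
$\nu=0$ of the target and invertible on the other summands. By Hensel's lemma
the completion splits as the kernel of this operator plus a part on which it is
invertible. The first part is centralized by $Z$. The second maps to zero in
$A$, where $[\omega]$ is central. So $Z$ centralizes $A_\mu$, and
$Ae_\mu=e_\mu Ae_\mu$. The same embedding shows that $e_\mu Ae_\eta\ne0$ forces
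$\eta\in W(\mu+pQ)$. Centrality of $[\omega]$ forces $|\eta|=|\mu|$, so
$\eta=\mu$. Thus $e_\mu$ is central.

By Theorem~\ref{det}(iii), a functional on an isotypic part of $A_\mu$ now has
the form $D\Theta$. It is rational, so $D$ kills every $\xi_iR(\mu)$. To see that
$A_\mu=A_\mu^G$, it remains to show that $R(\mu)$ is generated by $\C[\ep]$ and
the $\xi_i$. Kostant's harmonic polynomials, evaluated at $\xi$, give $m$
elements of the multiplicity space of $L(\lambda)$ in $R(\mu)$. Their degrees
are the $m_j$, and their determinant is nonzero \cite{Ko}. All $k_\alpha$ are
zero, so by \eqref{exps} and the argument of Theorem~\ref{det} they form a
basis.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Let $Q=A_2$ and $\mu_i=(\mu,\alpha_i)$. By Proposition~\ref{gen}, $A$ is the
direct sum of the ideals $A_\mu$. It is finite-dimensional by
Theorem~\ref{upper}. We bound $\dim A_\mu$ from below. By symmetry we may assume
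$\mu_1\ge\mu_2$.

\smallskip
{\em Case} (I). By Theorem~\ref{flag}, $\dim A_\mu=|W\mu|$. These ideals
contribute $3p^2-3p+1$ in total.

\smallskip
{\em Case} (II). Here $W_\mu=1$, $k_{\alpha_1}=k_{\alpha_2}=0$ and $k_\theta=1$.
The only charge with $d_\mu(\nu)<0$ is $\nu=-\theta$. Lemma~\ref{polar} applies
to all three positive roots with $n=1$. So polar coefficients have order at
least $3$ in $\ep$. By Proposition~\ref{crit}, $\dim A_\mu$ is at least the
dimension of $R(\mu)/\sum\xi_iR(\mu)$ in degrees at most $2$.

The module $\mathcal D_\mu$ has the basis $(\alpha_i,\ep)\varpi_i$, $i=1,2$.
Hence
$$H_\mu=\C[\ep]/\big((\alpha_1,\ep)(\varpi_1,\ep),\ (\alpha_2,\ep)(\varpi_2,\ep)\big)$$
has graded dimensions $1,2,1$. A function of degree zero in $R(\mu)$ has type $0$
for both simple roots, so it is constant. Thus $\sum\xi_iR(\mu)$ contains only one
of the two copies of $\g$ in degree one. So $A_\mu$ contains $H_\mu\oplus\g$, and
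$\dim A_\mu\ge12$.

\smallskip
{\em Cases} (III) {\em and} (IV). Here $k_{\alpha_1}=1$ and $k_{\alpha_2}=0$. If
$\nu\in Q$ and $\nu+\varpi_1$ is dominant, then $\nu$ is a sum of positive roots,
so $d_\mu(\nu)\ge0$. By Lemma~\ref{lower}(i), $|\mu\rangle$ lies in the top level
of $V|\mu\rangle$. The constant map $\varpi_1$ belongs to $\mathcal D_\mu$. So
$\ph_\mu(v)\ne0$ for some $v\in\h\otimes T_\theta$, and $[v]e_\mu$ is not
nilpotent. Hence $G$ acts nontrivially on the semisimple quotient of $A_\mu$.

The connected group $G$ fixes the central idempotents of this quotient, and the
invariants form a local ring. So the quotient is $M_d(\C)$, with $d\ge3$. Then
$A_\mu$ is the algebra of $d\times d$ matrices over a local algebra containing
$A_\mu^G$. Therefore
\begin{equation}\label{nine}
\dim A_\mu\ge9\dim A_\mu^G\ge9 .
\end{equation}

In Case (III) we claim that $A_\mu^G=H_\mu$. Here $W_\mu=1$, $k_\theta=1$ and
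$\mathfrak a_\mu=((\varpi_1,\ep),(\alpha_2,\ep)^2)$, so
$H_\mu\cong\C[x]/(x^2)$. By Proposition~\ref{crit} we must show that the polar
coefficients of $G$-invariant tensors $\sum a_j\otimes b_j$ lie in
$\mathfrak a_\mu$. The charges with $d_\mu(\nu)<0$ are among $-\theta$,
$-\alpha_1$ and $-3\varpi_1$. By Lemma~\ref{polar}, $(\theta,\ep)$ divides
$c_{-\theta}$, $(\alpha_1,\ep)$ divides $c_{-\alpha_1}$, and both divide
$c_{-3\varpi_1}$.

On the line $(\alpha_2,\ep)=0$, the functional $\ph_{\mu+\ep}$ kills all vectors
of positive type for $\alpha_2$. So it is invariant under a lift of
$s_{\alpha_2}$ to $G$. As $s_{\alpha_2}\theta=\alpha_1$, we get
$c_{-\theta}=c_{-\alpha_1}$ on this line. Modulo terms of order two, the polar
coefficient is therefore a multiple of $(\theta+\alpha_1,\ep)=3(\varpi_1,\ep)$.
This proves the claim, and $\dim A_\mu\ge18$.

\smallskip
Cases (II), (III) and (IV) contain $p(p-1)/2$, $p(p-1)$ and $p(p+1)$ weights.
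Altogether
$$\dim A\ge(3p^2-3p+1)+6p(p-1)+18p(p-1)+9p(p+1)=36p^2-18p+1 .$$
Since $\dim A\le\dim\PP(V)$, Theorem~\ref{upper} shows that all our inequalities
are equalities, and that no other $\mu$ occurs. With Proposition~\ref{gen} this
proves Theorem A. Equality in \eqref{nine} gives (III) and (IV).

It remains to find the product on $A_\mu=H_\mu\oplus\g$ in Case (II). As above,
$A_\mu$ is a $d\times d$ matrix algebra over a local algebra. Here $d^2$ divides
$12$. Also $d\neq2$, since $G$ acts trivially on $M_2(\C)$ and $A_\mu^G$ is
commutative. So $A_\mu$ is local, with radical $\mathfrak m\oplus\g$, where
$\mathfrak m$ is the maximal ideal of $H_\mu$. By Schur's lemma
$\mathfrak m\g=0$. The induced product on
$(\mathfrak m\oplus\g)/\mathfrak m\cong\g$ is $G$-invariant and nilpotent, hence
zero. So $xx'=(x,x')\zeta$ for $x,x'\in\g$, with $\zeta$ in the socle of $H_\mu$.

To see that $\zeta\ne0$, choose $t\in T_\theta$ such that $\ph_{\mu+\ep}(t)$ is
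the map $\vartheta=(\alpha_1,\ep)\varpi_1+O(\ep^2)$. Let
$v=\sum_i(h_i\otimes t)*(h_i\otimes t)$, where $h_1,h_2$ is an orthonormal basis
of $\h$. Then $\ph_{\mu+\ep}(v)=|\vartheta|^2$ and
$v-\pr v\in v_0\otimes T_{2\theta}$. By \eqref{trig}, the class of $v$ in $A_\mu$
is $|\vartheta|^2=\frac23(\alpha_1,\ep)^2\in H_\mu$, which is nonzero. So
$\zeta\neq0$. The product on the degree one part of $H_\mu$ is nondegenerate as
well. Thus $A_\mu=\C\oplus\C^{10}\oplus\C$, with the product given by a
nondegenerate symmetric form on $\C^{10}$. This is (II).
\end{proof}

In view of \eqref{rankone}, Theorem B and Theorem~\ref{flag}, the next result
completes the proof of Theorem D.

\begin{proposition}\label{fail}
If $Q$ has rank at least three, then $A$ is not a direct sum of ideals having
one irreducible module each.
\end{proposition}

\begin{proof}
We shall choose $\lambda\in Q\cap P_+$ with $|\lambda|^2=4$, and $\mu\in P_+$
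with all $(\mu,\alpha_i)<p$, so that two conditions hold.
\begin{itemize}
\item[(a)] $\mu'=\mu-p\lambda/2$ lies in the span of the roots orthogonal to
$\lambda$.
\item[(b)] $\gamma=\mu-p\lambda$ is not in $W\mu$.
\end{itemize}
Let $J=\{i:(\lambda,\alpha_i)=0\}$. By (a) and dominance, $\mu'$ is a nonnegative
combination of the $\alpha_i$, $i\in J$. Also $(\nu,\lambda)\le|\nu|^2$ for all
$\nu\in Q$, by the Cauchy--Schwarz inequality and integrality. So if
$(\nu,\alpha_i)\ge0$ for all $i\in J$, then
$$d_\gamma(\nu)=\tfrac p2\big(|\nu|^2-(\nu,\lambda)\big)+(\mu',\nu)\ge0 .$$
By Lemma~\ref{lower}(i), the top level of $V|\gamma\rangle$ is
$A|\gamma\rangle$. It contains $|\mu\rangle$, since $d_\gamma(\lambda)=0$ and
$o(e^{-\sqrt p\lambda})|\gamma\rangle$ is a nonzero multiple of $|\mu\rangle$. The
same lemma, applied to $\mu$ and all nodes, gives $A|\mu\rangle=\C|\mu\rangle$.

Suppose $A$ decomposed as in the statement. The ideal acting nontrivially on
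$\C|\mu\rangle$ would be a local algebra, so its unit $\iota$ would satisfy
$\iota=\iota e_\mu$. By (b), $\iota|\gamma\rangle=0$. As $\iota$ is central, it
would kill $A|\gamma\rangle$, and hence $|\mu\rangle$. This is a contradiction.

We now list $\lambda$ and $\mu$ in the standard coordinates.

For $D_n$ with $n\ge3$, including $D_3=A_3$, take $\lambda=(2,0,\dots,0)$ and
$\mu=(p,1,\dots,1)$. Here $p\ge3$, and (b) holds because $W$ changes an even
number of signs.

For $A_n$ with $n\ge4$, take $\lambda=(1,1,0,\dots,0,-1,-1)$ and
$\mu=(p-1,1,0,\dots,0,-2,2-p)$. Here $p\ge4$, and (b) holds because the largest
entry of $\gamma$ is $p-2$.

For $E_6$, $E_7$, $E_8$ we have $p\ge11$. Use the subsystem $D_l$ with
$l=5,6,8$. In its coordinates the remaining roots have entries $\pm\frac12$ or
$0$. Take $\lambda=(2,0,\dots,0)$ and $\mu=(p,c,1,\dots,1)$, where $c\in\{1,2\}$
makes the sum of the entries even. If $(\alpha,\lambda)=1$, then
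$|(\alpha,\mu)-p/2|\le4$. If $(\alpha,\lambda)=2$, then
$1\le|(\alpha,\mu)-p|\le2$. So $\lambda$ and $\mu$ are dominant for a common
positive system. The only roots with $(\alpha,\mu)\ge p$ are the
$\epsilon_1+\epsilon_j=(\epsilon_1-\epsilon_k)+(\epsilon_j+\epsilon_k)$, and they
are not simple. Every root with $(\alpha,\mu)\in p\Z$ is orthogonal to
$\lambda$. The stabilizer of $\mu$ in $W\ltimes pQ$ is generated by reflections,
so it preserves the function $(\,\cdot\,,\lambda)$. No map
$x\mapsto w(x-p\lambda)$ does so, and (b) follows.
\end{proof}

\section{Final remarks}

\begin{itemize}
\item[(i)] We have neither proved nor disproved that $\dim A(V)=\dim\PP(V)$ in
rank at least three. By the proof of Proposition~\ref{fail}, a computation of
$A(V)$ must there include components $e_\mu Ae_\eta$ with $\mu\ne\eta$.
\item[(ii)] In Sections~\ref{s:det} and~\ref{s:log} the bound $p\ge h-1$ enters
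only through Theorem~\ref{sug}. For $A_1$ and $A_2$ it is no restriction.
\item[(iii)] Theorem C concerns singular vectors. It does not bound the Jordan
blocks of $L(0)$ on the rest of a module.
\end{itemize}

\section{Appendix}

\subsection{Two computations in rank one}
Let $Q=\Z\beta$ be of type $A_1$, and put $f=f_1$ and $t=(\mu,\beta)$. The case
$n=2$ of the first lemma is \cite[Lemma 3.4]{AM1}. For the use of Morris'
identity in this setting, see \cite{ALM}.

\begin{lemma}\label{morris}
$\ph(f^ne^{-n\sqrt p\beta})$ is a nonzero multiple of $q_n(t)$.
\end{lemma}

\begin{proof}
Put $t'=p-1-t$ and $b=(n+1)p-1$. Up to sign, the polynomial in question is
$$\Res_{z_1,\dots,z_n}\prod_{i<j}(z_i-z_j)^{2p}\prod_iz_i^{-2np}(1+z_i)^{t'}.$$
For integers $t'\ge b$ this is, up to sign, the constant term of
$$\prod_i(1+z_i)^{t'-b}(1+z_i^{-1})^b\prod_{i\ne j}(1-z_i/z_j)^p.$$
By Morris' identity \cite{Mo}, it equals
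$$\prod_{j=0}^{n-1}\frac{(t'+jp)!\,((j+1)p)!}{(t'-b+jp)!\,(b+jp)!\,p!}.$$
This is a nonzero multiple of $\prod_{j=0}^{n-1}\binom{t'+jp}{b}$, which has the
same zeros as $q_n(t)$, with the same multiplicities.
\end{proof}

\begin{lemma}\label{bpz}
Let $F=e^{-\sqrt p\beta}$ and $E=f^2F$, and write
$\sigma(Y(F,z)E)=\sum_kg_kt^{4p-2+k}z^k$. Then $g_k\ne0$ for all odd $k\ge1$.
\end{lemma}

\begin{proof}
Put $\Delta=2p-1$. The vector $F$ is killed by
$$L(-1)^3-2(\Delta+1)L(-2)L(-1)+\Delta(\Delta+1)L(-3).$$
Applying $L(-1)$, $L(-2)$, $L(-3)$ to a vector $a$ changes $\sigma(Y(a,z)E)$ by
the operators
$$\partial_z,\qquad \frac{t^2}{4p}-z^{-1}\partial_z+\Delta z^{-2},\qquad z^{-2}\partial_z-2\Delta z^{-3}.$$
This gives the recursion
$$(k+2\Delta)(k+\Delta)(k-\Delta-1)\,g_k=(k-2)\,g_{k-2}.$$
By Wick's theorem the series is $e^{tz}$ times a Laurent polynomial in $z$. It is
nonzero, since $F$ and $E$ pair nontrivially. So it is not even in $z$. The
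smallest odd $k$ with $g_k\ne0$ is a root of the cubic factor, so it is
$-\Delta$. The recursion then gives $g_k\ne0$ for all odd $k\ge-\Delta$.
\end{proof}

\subsection{Degrees of generators}
Let $Q=A_2$ and $\beta=\alpha_1$. The second part of the next lemma is an
equivariant form of the Grauert--M\"ulich argument (cf.\ \cite{OSS}).

\begin{lemma}\label{gap}
Let $U$ be a $W$-module. Let $\ell_1,\dots,\ell_r$ be a basis of $U^*$, and let
$n_i\ge0$ be integers with $s_\beta\ell_i=(-1)^{n_i}\ell_i$. Let $E$ be the
$Z$-module of equivariant polynomial maps $F:\h\to U$ with
$\beta^{n_i}\mid\ell_i\circ F$ for all $i$.
\begin{itemize}
\item[(i)] $E$ is free of rank $r$, and the degrees $d_1\le\dots\le d_r$ of a
homogeneous basis have sum $3\sum n_i$.
\item[(ii)] Suppose that for each nonzero proper submodule $U'\subset U$, the
maps in $E$ with values in $U'$ have a basis whose average degree is at least
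that of $E$. Then there are no gaps: $d_{j+1}\le d_j+1$ for all $j$.
\end{itemize}
\end{lemma}

\begin{proof}
The module $E$ is the kernel of a map from the free module $(S\otimes U)^W$ to
$\bigoplus S/(\beta^{n_i})$, which has no nonzero submodule of finite length. So
$E$ has depth two and is free. Away from the mirrors it imposes no condition.
After completion at a general point of the mirror $\beta=0$, it has the basis
$\beta^{n_i}\ell_i^*$, where the $\ell_i^*$ form the dual basis. Hence the
determinant of a basis of $E$ is a nonzero multiple of
$(\alpha_1\alpha_2\theta)^{\sum n_i}$. This proves (i).

The gradients of the two generators of $Z$ are invariant vector fields tangent to
the mirrors. They preserve $E$ and raise degrees by $0$ and $1$. If
$d_{j+1}\ge d_j+2$, they preserve the span $E'$ of the first $j$ basis elements.
They span the tangent space at each regular point $x$. So the subspace
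$E'(x)\subset U$ is constant on the connected set of regular points. It is
therefore a proper $W$-submodule $U'$. Being a direct summand, $E'$ consists of
all maps in $E$ with values in $U'$. Its average degree is smaller than that of
$E$, contrary to the assumption.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHMMS} T. Abe, T. Horiguchi, M. Masuda, S. Murai and T. Sato,
Hessenberg varieties and hyperplane arrangements, {\em J. Reine Angew. Math.}
{\bf 764} (2020), 241--286.

\bibitem{ALM} D. Adamovi\'c, X. Lin and A. Milas, ADE subalgebras of the triplet
vertex algebra $\W(p)$: $A$-series, {\em Commun. Contemp. Math.} {\bf 15} (2013).

\bibitem{AM1} D. Adamovi\'c and A. Milas, On the triplet vertex algebra $\W(p)$,
{\em Adv. Math.} {\bf 217} (2008), 2664--2699; arXiv:0707.1857.

\bibitem{AM2} D. Adamovi\'c and A. Milas, The structure of Zhu's algebras for
certain $\W$-algebras, {\em Adv. Math.} {\bf 227} (2011), 2425--2456.

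\bibitem{AM3} D. Adamovi\'c and A. Milas, $C_2$-cofinite $\W$-algebras and their
logarithmic representations, arXiv:1212.6771.

\bibitem{AMW} D. Adamovi\'c, A. Milas and Q. Wang, On parafermion vertex algebras
of $\mathfrak{sl}(2)$ and $\mathfrak{sl}(3)$ at level $-3/2$,
{\em Commun. Contemp. Math.} {\bf 24} (2022).

\bibitem{AV} D. Adamovi\'c and I. Vukorepa, A $C_2$-cofinite non-rational
principal $W$-algebra of type $D_4$, arXiv:2611.28661.

\bibitem{Ar} T. Arakawa, Rationality of $W$-algebras: principal nilpotent cases,
{\em Ann. of Math.} {\bf 182} (2015), 565--604.

\bibitem{ACL} T. Arakawa, T. Creutzig and A. Linshaw, $W$-algebras as coset
vertex algebras, {\em Invent. Math.} {\bf 218} (2019), 145--195.

\bibitem{BM} J. Bandlow and G. Musiker, A new characterization for the
$m$-quasiinvariants of $S_n$ and explicit basis for two row hook shapes,
{\em J. Combin. Theory Ser. A} {\bf 115} (2008), 1333--1357.

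\bibitem{DGRZ} C. Dong, X. Gao, L. Ren and Y. Zhu, Zhu's algebra and
$C_2$-cofiniteness of vertex operator algebras, arXiv:2612.50767.

\bibitem{DJ} C. Dong and C. Jiang, Bimodules associated to vertex operator
algebras, {\em Math. Z.} {\bf 259} (2008), 799--826.

\bibitem{DLM} C. Dong, H. Li and G. Mason, Vertex operator algebras and
associative algebras, {\em J. Algebra} {\bf 206} (1998), 67--96.

\bibitem{DM} C. Dong and G. Mason, On quantum Galois theory,
{\em Duke Math. J.} {\bf 86} (1997), 305--321.

\bibitem{FFL} B. Feigin, E. Feigin and P. Littelmann, Zhu's algebras,
$C_2$-algebras and abelian radicals, {\em J. Algebra} {\bf 329} (2011), 130--146.

\bibitem{FT} B. Feigin and I. Tipunin, Logarithmic CFTs connected with simple Lie
algebras, arXiv:1002.5047.

\bibitem{FZ} I. Frenkel and Y. Zhu, Vertex operator algebras associated to
representations of affine and Virasoro algebras, {\em Duke Math. J.} {\bf 66}
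(1992), 123--168.

\bibitem{GG} M. Gaberdiel and T. Gannon, Zhu's algebra, the $C_2$ algebra, and
twisted modules, {\em Contemp. Math.} {\bf 497} (2009), 65--78.

\bibitem{He} W. Hesselink, Characters of the nullcone, {\em Math. Ann.}
{\bf 252} (1980), 179--182.

\bibitem{Ko} B. Kostant, Lie group representations on polynomial rings,
{\em Amer. J. Math.} {\bf 85} (1963), 327--404.

\bibitem{Li1} H. Li, Symmetric invariant bilinear forms on vertex operator
algebras, {\em J. Pure Appl. Algebra} {\bf 96} (1994), 279--297.

\bibitem{Li2} H. Li, Some finiteness properties of regular vertex operator
algebras, {\em J. Algebra} {\bf 212} (1999), 495--514.

\bibitem{Li3} H. Li, The regular representation, Zhu's $A(V)$-theory, and induced
modules, {\em J. Algebra} {\bf 238} (2001), 159--193.

\bibitem{Mo} W. G. Morris, {\em Constant term identities for finite and affine
root systems: conjectures and theorems}, Ph.D. thesis, University of
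Wisconsin--Madison, 1982.

\bibitem{NT} K. Nagatomo and A. Tsuchiya, The triplet vertex operator algebra
$W(p)$ and the restricted quantum group $\overline U_q(sl_2)$ at
$q=e^{\pi i/p}$, {\em Adv. Stud. Pure Math.} {\bf 61} (2011), 1--49.

\bibitem{OSS} C. Okonek, M. Schneider and H. Spindler, {\em Vector bundles on
complex projective spaces}, Birkh\"auser, 1980.

\bibitem{PRV} K. R. Parthasarathy, R. Ranga Rao and V. S. Varadarajan,
Representations of complex semi-simple Lie groups and Lie algebras,
{\em Ann. of Math.} {\bf 85} (1967), 383--429.

\bibitem{Se} A. M. Semikhatov, A note on the ``logarithmic-$W_3$'' octuplet
algebra and its Nichols algebra, arXiv:1301.2227.

\bibitem{S1} S. Sugimoto, On the Feigin--Tipunin conjecture,
{\em Selecta Math.} {\bf 27} (2021); arXiv:2004.05769.

\bibitem{S2} S. Sugimoto, Simplicity of higher rank triplet $W$-algebras,
{\em Int. Math. Res. Not.} (2023); arXiv:2105.00638.

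\bibitem{Zhu} Y. Zhu, Modular invariance of characters of vertex operator
algebras, {\em J. Amer. Math. Soc.} {\bf 9} (1996), 237--302.

\end{thebibliography}
\end{document}
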